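\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\hn}[1]{|#1|_{\mathbb H}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\drho}{\,\frac{d\rho}{\rho^{1+s}}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[Nonlocal minimal surfaces in the Heisenberg group]{Regularity theory for nonlocal minimal surfaces in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
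We study nonlocal energies on the Heisenberg group $\Hn$ at the endpoint of linear growth, where minimizers are described by sets of least fractional perimeter. For all $n\ge1$ and $s\in(0,1)$ we prove that such a set has locally finite Euclidean perimeter. We also prove that its boundary is a $C^\infty$ hypersurface without characteristic points, outside a closed set of Hausdorff dimension strictly less than $Q-2$, where $Q=2n+2$. No regularity is assumed in advance and no monotonicity formula is used.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes the minimizers of the nonlocal energy
\begin{equation}\label{energy}
\mathcal E(u;U)=\frac12\iint_{\mathcal C_U}G\left(\frac{|u(\xi)-u(\eta)|}{\hn{\eta^{-1}\xi}^s}\right)\frac{d\xi\,d\eta}{\hn{\eta^{-1}\xi}^{Q}}
\end{equation}
on the Heisenberg group $\Hn$, $n\ge1$, in the limiting case $G(\tau)=\tau$. Here $s\in(0,1)$, $Q=2n+2$, $\hn{\cdot}$ is the homogeneous norm, and $\mathcal C_U=(U\times\Hn)\cup(\Hn\times U)$. On indicator functions this energy is the fractional perimeter
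\[
\Per_s(E;U)=L(E\cap U,E^c)+L(E\setminus U,U\setminus E),
\]
where
\[
L(A,B)=\int_A\int_BK(\eta^{-1}\xi)\,d\eta\,d\xi,\qquad K(\xi)=\hn{\xi}^{-Q-s}.
\]
A measurable set $E\subset\Hn$ is \emph{$s$-minimal} in an open set $\Omega$ if $\Per_s(E;U)\le\Per_s(F;U)$ whenever $U\Subset\Omega$ is open and $F\setminus U=E\setminus U$.

We first recall the superlinear case. Under the condition $1<p\le\tau G'(\tau)/G(\tau)\le q<\infty$, Fang and Zhang \cite{FZ} proved local boundedness, H\"older continuity and a Harnack inequality for the Euler--Lagrange equation of \eqref{energy}. Their work extends the results of \cite{MPPP,PP} for $G(\tau)=\tau^p$; see \cite{Kar,MT} for later developments. The restriction $p>1$ cannot be dropped, since for $G(\tau)=\tau$ the indicator of a vertical half-space is a minimizer. At this endpoint the regularity problem concerns the level sets of minimizers, which are $s$-minimal (see \cite{BDLV} for the Euclidean case).

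In $\R^N$ the theory of $s$-minimal sets was founded by Caffarelli, Roquejoffre and Savin \cite{CRS}. They proved that flat boundaries are $C^{1,\alpha}$, and they bounded the dimension of the singular set by means of a monotonicity formula. Savin and Valdinoci \cite{SV} lowered that bound to $N-3$. Barrios, Figalli and Valdinoci \cite{BFV} proved smoothness of the regular part, and Cinti, Serra and Valdinoci \cite{CSV} obtained universal bounds for the classical perimeter.

Much less is available in $\Hn$. Fractional perimeters on Carnot groups were studied in \cite{FMPPS}, and calibrations, the minimality of half-spaces and $\Gamma$-convergence in \cite{CDPP}. To our knowledge there is no earlier regularity theorem for the boundaries of $s$-minimal sets in any Heisenberg group. For the local counterpart, the horizontal perimeter, we mention the smoothness of Lipschitz minimal graphs for $n\ge2$ in \cite{CCM} and the height estimate in \cite{MV}. In $\mathbb H^1$ there are minimizers of the horizontal perimeter that are merely Lipschitz \cite{Rit}.

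Three obstacles separate $\Hn$ from $\R^N$. No suitable monotonicity formula is known, so blow-up limits need not be cones. A general smooth deformation does not keep the kernel $K$ comparable to itself. Finally, a minimal boundary can have characteristic points, where it is not close to a vertical hyperplane at any scale.

To state the results, let $\partial E$ be the set of points around which every ball meets both $E$ and $E^c$ in positive measure. Near any other point, $E$ has full or zero measure, and we modify $E$ on a null set so that it is full or empty there. A point $\xi\in\partial E$ is \emph{regular} if, near $\xi$, $E$ coincides up to a null set with $\{\varphi<0\}$ for a $C^\infty$ function $\varphi$ whose horizontal gradient satisfies $\nabla_H\varphi(\xi)\ne0$. The remaining points of $\partial E\cap\Omega$ form the \emph{singular set} $\Sigma(E)$, which is closed in $\Omega$. Note that characteristic points count as singular. We write $T=\partial_t$ for the vertical vector field.

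Our first result is a gain from $s$ horizontal derivatives to one full derivative in every direction, including the vertical one.

\begin{theorem}[Perimeter estimates]\label{thm1}
Let $E$ be $s$-minimal in $B_{6r}(\xi_0)$. Then $E$ has finite Euclidean perimeter in $B_r(\xi_0)$, and
\[
|\nabla_H\one_E|(B_r(\xi_0))\le Cr^{Q-1},\qquad|T\one_E|(B_r(\xi_0))\le Cr^{Q-2},
\]
with $C=C(n,s)$. If $n=1$ and $E$ is $s$-minimal in all of $\mathbb H^1$, then $\one_E$ is monotone in $t$.
\end{theorem}

The proof adapts the translation argument of \cite{SV,CSV}. We localize left translations by contact flows, which respect the kernel. The second result is an $\varepsilon$-regularity theorem.

\begin{theorem}[Flatness implies smoothness]\label{thm2}
There is $\varepsilon_0=\varepsilon_0(n,s)>0$ with the following property. If $E$ is $s$-minimal in $B_1$ and
\begin{equation}\label{flat}
B_1\cap\{x_1<-\varepsilon_0\}\subset E\cap B_1\subset\{x_1<\varepsilon_0\},
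\end{equation}
then every point of $\partial E\cap B_{1/2}$ is regular.
\end{theorem}

The case $n=1$ is included. There the linearization of the local minimal surface equation at a vertical plane differentiates in one direction only, whereas the nonlocal linearization sees the whole plane. We improve flatness under a hypothesis at all larger scales, as in \cite{CRS}, and we use a blow-up and Liouville argument in the spirit of Serra \cite{Ser}. The argument approximates the boundary by polynomial graphs of any order at once. It needs neither a Harnack inequality nor Schauder estimates for vector fields depending on the unknown surface.

The main theorem has no flatness hypothesis. In it, $\cH^d$ is the Hausdorff measure of the Heisenberg distance.

\begin{theorem}[Regularity of $s$-minimal boundaries]\label{thm3}
There is $\gamma=\gamma(n,s)>0$ such that, for every set $E$ that is $s$-minimal in $\Omega\subset\Hn$,
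\[
\cH^{Q-2-\gamma}(\Sigma(E))=0.
\]
The regular points form a $C^\infty$ hypersurface that is open and dense in $\partial E\cap\Omega$.
\end{theorem}

The regular part has dimension $Q-1$ in the Heisenberg metric and $Q-2=2n$ in the Euclidean metric. Theorem \ref{thm3} implies that $\Sigma(E)$ has Euclidean dimension at most $2n-\gamma$, so it is of lower dimension in both senses. In place of a monotonicity formula, the proof uses the measure $T\one_E$ supplied by Theorem \ref{thm1}. Together with a strong comparison principle, it shows that typical blow-ups at singular points are vertical cylinders, to which the Euclidean theory applies.

\begin{corollary}\label{cor}
Let $G(\tau)=\tau$, and let $u\in L^\infty(\Hn)$ minimize $\mathcal E(\cdot;U)$, for its own values outside $U$, in every open $U\Subset\Omega$. Then $u\in BV_{\rm loc}(\Omega)$ in the Euclidean sense. For every $\lambda\in\R$, the boundary of $\{u>\lambda\}$ in $\Omega$ is a $C^\infty$ hypersurface outside a closed $\cH^{Q-2-\gamma}$-null set.
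\end{corollary}

The singular set can have dimension $n$ (Remark \ref{example}). We do not determine the best $\gamma$, nor the structure of $\partial E$ at singular points. Our constants are not claimed to be uniform as $s\to1$, so we assert nothing about the horizontal perimeter.

Section \ref{sec2} fixes notation and lists the results we quote. Section \ref{sec3} contains the energy estimates and the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{sec4}, and Theorem \ref{thm3} and Corollary \ref{cor} in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

Points of $\Hn$ are written $\xi=(z,t)$ with $z=(x_1,\dots,x_{2n})$. The product is
\[
(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big),\qquad\omega(z,z')=\sum_{i=1}^n(x_ix'_{n+i}-x_{n+i}x'_i).
\]
The horizontal gradient $\nabla_H$ has components $X_i=\partial_{x_i}-\frac12x_{n+i}T$ and $X_{n+i}=\partial_{x_{n+i}}+\frac12x_iT$, and $[X_i,X_{n+i}]=T$. The dilations are $\delta_\rho(z,t)=(\rho z,\rho^2t)$, and $\hn{\xi}=(|z|^4+t^2)^{1/4}$.

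Since $\hn\xi^2=\big||z|^2+it\big|$ and $|2z\cdot z'+\frac i2\omega(z,z')|\le2|z||z'|$, the function $d(\xi,\eta)=\hn{\eta^{-1}\xi}$ is a distance. Its balls are $B_r(\xi)$, and $B_r=B_r(0)$. The symbol $|\cdot|$ denotes the Euclidean norm or Lebesgue measure. On bounded sets,
\begin{equation}\label{compare}
C^{-1}|\xi-\eta|\le d(\xi,\eta)\le C|\xi-\eta|^{1/2}.
\end{equation}
Minimality is preserved by complementation, left translations, dilations, and unitary rotations of $z$. These rotations act transitively on the \emph{vertical half-spaces} $\{e\cdot z<0\}$, $|e|=1$. Constants $C,c>0$ depend on $n$, $s$ and the indicated parameters.

We quote three results.
\begin{itemize}
\item[(Q1)] (Franchi, Serapioni and Serra Cassano \cite{FSSC}.) If $\nabla_H\one_E$ is a Radon measure, then for $|\nabla_H\one_E|$-a.e.\ $\xi$ the sets $\delta_{1/r}(\xi^{-1}E)$ converge in $L^1_{\rm loc}$ to a vertical half-space as $r\to0$.
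\item[(Q2)] (\cite{CRS,SV}.) Let $E'\subset\R^N$, $N\ge2$, minimize in every ball the perimeter defined by the kernel $|z|^{-N-s}$. Then $\partial E'$ is a $C^1$ hypersurface outside a closed set $\Sigma'$, which is null for the $d$-dimensional Euclidean Hausdorff measure for every $d>N-3$. In particular $\Sigma'=\emptyset$ if $N=2$.
\item[(Q3)] (\cite[2.10.19]{Fed}.) Let $S\subset\Hn$ be a Borel set and $d>0$, and let $\cH^d_\infty$ denote Hausdorff content. For $\cH^d$-a.e.\ $\xi\in S$ we have $\limsup_{r\to0}r^{-d}\cH^d_\infty(S\cap B_r(\xi))>0$. If $\mu\ge0$ is a Radon measure with $\mu(S)=0$, then $\mu(B_r(\xi))=o(r^d)$ for $\cH^d$-a.e.\ $\xi\in S$.
\end{itemize}

It is convenient to split the nonlocal mean curvature into scales. Fix $0\le\chi\in C_c^\infty(B_1)$, depending only on $\hn\eta$ and positive on $\overline B_{1/2}$. Normalize it so that
\[
K(\eta)=\int_0^\infty\chi_\rho(\eta)\drho,\qquad\chi_\rho(\eta)=\rho^{-Q}\chi(\delta_{1/\rho}\eta).
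\]
For a set $E$ and a function $\varphi$ define
\begin{align*}
I_E(\xi,\rho)&=\int(\one_{E^c}-\one_E)(\eta)\,\chi_\rho(\xi^{-1}\eta)\,d\eta,\\
I_\varphi(\xi,\rho)&=\int\sgn\big(\varphi(\eta)-\varphi(\xi)\big)\,\chi_\rho(\xi^{-1}\eta)\,d\eta .
\end{align*}
For any $E$, the function $I_E$ is bounded and smooth in $\xi$. Each of its $\xi$-derivatives is bounded for $\xi$ in a bounded set, uniformly in $E$ and in $\rho\ge\rho_0>0$.

\begin{lemma}\label{smooth}
Let $\varphi$ be smooth, with $\nabla_H\varphi\ne0$, on the closure of a bounded open set $O$. Then $I_\varphi$ is smooth on $\{(\xi,\rho):\rho\ge0,\ \overline B_\rho(\xi)\subset O\}$, and $I_\varphi(\xi,0)=0$. If $\varphi$ depends smoothly on finitely many parameters, so does $I_\varphi$. Each derivative is bounded in terms of $O$, $\min|\nabla_H\varphi|$ and finitely many derivatives of $\varphi$.
\end{lemma}

\begin{proof}
We have $I_\varphi(\xi,\rho)=\int\sgn(\Phi)\chi\,d\eta$, where $\Phi=\rho^{-1}(\varphi(\xi\delta_\rho\eta)-\varphi(\xi))$ is smooth in $(\xi,\rho,\eta)$ up to $\rho=0$. Its horizontal gradient in $\eta$ is $\nabla_H\varphi(\xi\delta_\rho\eta)\neq0$. After a partition of unity we may therefore use $\Phi$ as one of the integration variables, which gives smoothness and the bounds. At $\rho=0$ we have $\Phi=\nabla_H\varphi(\xi)\cdot z$ for $\eta=(z,t)$, and $\chi$ is even in $z$.
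\end{proof}

\section{Energy estimates and perimeter bounds}\label{sec3}

If $E$ is $s$-minimal in $\Omega$ and $A\subset E$ is relatively compact in $\Omega$, comparison with $E\setminus A$ gives
\begin{equation}\label{onesided}
L(A,E^c)\le L(A,E\setminus A).
\end{equation}
Both this and the next lemma follow \cite{CRS}.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] If $E$ is $s$-minimal in $\Omega$ and $B_r(\xi)\Subset\Omega$, then $\Per_s(E;B_r(\xi))\le Cr^{Q-s}$. Consequently $\Per_s(E;U)<\infty$ for every $U\Subset\Omega$.
\item[(b)] If in addition $\xi\in\partial E$, then $|B_r(\xi)\cap E|\ge cr^Q$ and $|B_r(\xi)\setminus E|\ge cr^Q$.
\item[(c)] Let $E_j$ be $s$-minimal in $B_{R_j}$, with $R_j\to\infty$. A subsequence converges a.e.\ and in $L^1_{\rm loc}$ to a set $E$ that is $s$-minimal in $\Hn$. If a compact set $Z$ is disjoint from $\partial E$, then for large $j$ it is disjoint from $\partial E_j$, and $E_j\cap Z=E\cap Z$.
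\end{itemize}
\end{lemma}

\begin{proof}
Take $\xi=0$. For $\eta\in B_\rho$, the triangle inequality gives
\begin{equation}\label{edge}
\int_{B_\rho^c}K(\eta^{-1}\eta')\,d\eta'\le C(\rho-\hn\eta)^{-s}.
\end{equation}
Hence $L(B_r,B_r^c)\le Cr^{Q-s}$. Comparison with $E\setminus B_r$ proves the estimate in (a), and finiteness in $U$ follows by covering.

For (b), put $A=E\cap B_\rho$ and $v(\rho)=|A|$. A ball of measure $2|A|$ centered at a point of $A$ has at least half of its measure in $A^c$. Thus $L(A,A^c)\ge c|A|^{1-s/Q}$. By \eqref{onesided}, $L(A,A^c)\le2L(A,B_\rho^c)$. Using \eqref{edge} and integrating in $\rho$, we get
\[
(R-\rho)\,v(\rho)^{1-s/Q}\le CR^{1-s}v(R),\qquad0<\rho<R\le r.
\]
The numbers $Y_i=r^{-Q}v\big(\frac r2(1+2^{-i})\big)$ therefore satisfy $Y_{i+1}\le(C2^iY_i)^{Q/(Q-s)}$. If $Y_0$ were small enough, we would have $Y_i\to0$ and $v(r/2)=0$, contrary to $0\in\partial E$. The same argument applies to $E^c$.

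For (c), note that by (a) the averages of $\one_{E_j}$ over balls of radius $\rho$ differ from $\one_{E_j}$ by at most $C_R\rho^s$ in $L^1(B_R)$. These averages are equicontinuous, which gives compactness. Let $F=E$ outside a ball $B$. Comparing $E_j$ with $(F\cap B)\cup(E_j\setminus B)$ yields
\begin{equation}\label{stability}
\Per_s(E_j;B)\le\Per_s(F;B)+L\big(B,(E_j\triangle E)\setminus B\big).
\end{equation}
The last term tends to zero by dominated convergence, since $L(B,B^c)<\infty$. Fatou's lemma shows that $E$ is $s$-minimal. The assertion about $Z$ follows from (b).
\end{proof}

The Euler--Lagrange inequality is obtained by the calibration method of Cabr\'e \cite{Cab}.

\begin{lemma}\label{EL}
Let $E$ be $s$-minimal in a neighborhood of $\xi_0\in\partial E$. Let $\varphi$ be smooth with $\nabla_H\varphi\ne0$ on $\overline B_{2\ell}(\xi_0)$. Suppose that $\varphi(\xi_0)=0$ and that $\varphi\le0$ a.e.\ in $E\cap B_{2\ell}(\xi_0)$. Then
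\begin{equation}\label{ELineq}
\int_0^\ell I_\varphi(\xi_0,\rho)\drho+\int_\ell^\infty I_E(\xi_0,\rho)\drho\le0 .
\end{equation}
If instead $\varphi\ge0$ a.e.\ in $B_{2\ell}(\xi_0)\setminus E$, the reverse inequality holds.
\end{lemma}

\begin{proof}
Let $\tilde\varphi=\varphi-\theta|\xi-\xi_0|^2$ with $\theta>0$ small, and let $A=E\cap B_{2\ell}(\xi_0)\cap\{\tilde\varphi>-\tau\}$. This set has positive measure and, up to null sets, shrinks to $\xi_0$ as $\tau\downarrow0$. Put
\[
m(\rho)=\int_A\int(\one_{E^c}-\one_{E\setminus A})(\eta)\,\chi_\rho(\xi^{-1}\eta)\,d\eta\,d\xi .
\]
Clearly $m(\rho)\ge\int_AI_E(\xi,\rho)\,d\xi$. If $\xi\in A$ and $\eta\in B_{2\ell}(\xi_0)\setminus A$, then
\[
(\one_{E^c}-\one_{E\setminus A})(\eta)\ge\sgn(\tilde\varphi(\eta)-\tilde\varphi(\xi)),
\]
because $\tilde\varphi(\eta)\le-\tau<\tilde\varphi(\xi)$ when $\eta\in E$. The right-hand side is antisymmetric, so its integral over $A\times A$ against $\chi_\rho$ vanishes. Hence $m(\rho)\ge\int_AI_{\tilde\varphi}(\xi,\rho)\,d\xi$ for $\rho\le\ell$, once $A\subset B_\ell(\xi_0)$.

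By Lemma \ref{smooth} these lower bounds are integrable against $\rho^{-1-s}d\rho$, and $L(A,E^c)<\infty$. So \eqref{onesided} gives
\[
\int_A\Big(\int_0^\ell I_{\tilde\varphi}(\xi,\rho)\drho+\int_\ell^\infty I_E(\xi,\rho)\drho\Big)d\xi\le L(A,E^c)-L(A,E\setminus A)\le0.
\]
Divide by $|A|$, let $\tau\to0$, and then let $\theta\to0$. For the last assertion, use $E^c$ and $-\varphi$.
\end{proof}

At a regular point both inequalities apply. Thus
\begin{equation}\label{H0}
\int_0^\infty I_E(\xi,\rho)\drho=0\quad\text{at every regular point }\xi\in\Omega,
\end{equation}
and the integral converges absolutely. We next compare $E$ with its left translates $aE$.

\begin{proposition}\label{second}
There is $\tau_0>0$ such that, if $E$ is $s$-minimal in $B_6$ and $a\in\Hn$ has Euclidean norm $|a|\le\tau_0$, then
\[
L\big((E\setminus aE)\cap B_1,\,(aE\setminus E)\cap B_1\big)\le C|a|^2 .
\]
\end{proposition}

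\begin{proof}
A vector field $V$ is a contact field if every $[V,X_i]$ is horizontal. Its flow then preserves the horizontal distribution. Computing the brackets shows that the contact fields are exactly
\[
V_f=fT+\sum_{i=1}^n\big((X_{n+i}f)X_i-(X_if)X_{n+i}\big),\qquad f\in C^\infty;
\]
see \cite{KR}. Write $a=\tau e$ with $|e|=1$. The generator of the left translations by $\tau e$ commutes with all $X_i$, so it equals $V_f$ for a polynomial $f$. Choose $\zeta\in C_c^\infty(B_4)$ with $\zeta=1$ on $B_3$, and let $\Psi_\tau$ be the flow of $V_{\zeta f}$. For small $|\tau|$ it coincides on $B_2$ with the left translation by $\tau e$. All estimates below are uniform in $e$.

Let $(\xi,\eta)\in\mathcal C_{B_5}$, $d=d(\xi,\eta)$ and $(Z,\Theta)=\Psi_\tau(\eta)^{-1}\Psi_\tau(\xi)$. We claim that
\begin{equation}\label{contact}
|\partial_\tau^mZ|\le Cd,\qquad|\partial_\tau^m\Theta|\le Cd^2\qquad(m=1,2).
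\end{equation}
Suppose $d\le1$ and write $\xi=\eta(z,t)$. Then $Z$ and $\Theta$ are smooth in $(\tau,\eta,z,t)$ and vanish at $(z,t)=0$. Since $\Psi_\tau$ preserves horizontal vectors, $\nabla_z\Theta$ also vanishes at $(z,t)=0$, for all $\tau$ and $\eta$. The same then holds for the $\tau$-derivatives, and Taylor's formula gives \eqref{contact}. If $d\ge1$, one of the two points is in $B_5$, and the other is either in $B_5$ or fixed by the flow. The product formula gives $|\partial_\tau^mZ|\le C$ and $|\partial_\tau^m\Theta|\le Cd$, which proves the claim.

By \eqref{contact}, for small $|\tau|$ the quantity $|Z|^4+\Theta^2$ is comparable to $d^4$, and its first two $\tau$-derivatives are $O(d^4)$. If $J_\tau$ is the Jacobian of $\Psi_\tau$, it follows that
\[
\big|\partial_\tau^2\big[K(Z,\Theta)J_\tau(\xi)J_\tau(\eta)\big]\big|\le CK(\eta^{-1}\xi).
\]
Write $\Per=\Per_s(\cdot;B_5)$ and $E_\tau=\Psi_\tau(E)$. A change of variables and Lemma \ref{basic}(a) give
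\[
\Per(E_\tau)+\Per(E_{-\tau})-2\Per(E)\le C\tau^2\Per(E)\le C\tau^2 .
\]
Since $\Per(E_{-\tau})\ge\Per(E)$, we obtain $\Per(E_\tau)\le\Per(E)+C\tau^2$. Finally,
\[
\Per(E\cup E_\tau)+\Per(E\cap E_\tau)+2L(E\setminus E_\tau,E_\tau\setminus E)=\Per(E)+\Per(E_\tau),
\]
and each of the first two terms is at least $\Per(E)$. As $E_\tau\cap B_1=aE\cap B_1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By translation and dilation we may take $\xi_0=0$ and $r=1$. Put $m_+=|(aE\setminus E)\cap B_1|$ and $m_-=|(E\setminus aE)\cap B_1|$. Since $K(\eta^{-1}\xi)\ge c$ on $B_1\times B_1$, Proposition \ref{second} gives $m_+m_-\le C|a|^2$. Also
\[
|m_+-m_-|\le|(a^{-1}B_1)\triangle B_1|\le C|a|.
\]
Therefore $m_++m_-\le C|a|$. It follows that $|Y\one_E|(B_1)\le C$ for every right-invariant vector field $Y$ of unit length at the origin. The field $T$ is of this kind, and each $X_i$ and $\partial_{x_i}$ differs from such a field by a linear function times $T$. This proves the estimates.

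Now let $n=1$, let $E$ be $s$-minimal in $\mathbb H^1$, and let $a=(0,\tau)$. Apply Proposition \ref{second} to $\delta_{1/R}E$ and $\delta_{1/R}a=(0,\tau R^{-2})$. For large $R$ we find
\[
L\big((E\setminus aE)\cap B_R,(aE\setminus E)\cap B_R\big)\le C\tau^2R^{Q-4-s}=C\tau^2R^{-s}.
\]
Letting $R\to\infty$ shows that $E\subset aE$ or $aE\subset E$, up to null sets. The same alternative holds along some sequence $\tau\downarrow0$, so $T\one_E$ has a sign.
\end{proof}

\section{Smoothness of flat boundaries}\label{sec4}

In this section we write $\xi=(x,w)$, where $x=x_1$ and $w=(y,t)\in\R^{2n-1}\times\R$. Put
\[
D_r=\{w:\hn{(0,w)}<r\},\qquad C_r=(-r,r)\times D_r,
\]
so that $B_r\subset C_r\subset B_{2r}$. In the homogeneous order $[\alpha]$ of a monomial $w^\alpha$ or a derivative $\partial^\alpha$, the variable $t$ counts twice. Let $\mathcal P_k$ be the span of the monomials with $[\alpha]\le k$. We say that $E$ is \emph{$h$-close to $P$ in $C_r$} if $E$ contains $C_r\cap\{x<P(w)-h\}$ and does not meet $C_r\cap\{x>P(w)+h\}$.

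\subsection{The linearized equation}
For $\nu\in\R^{2n-1}$ with $|\nu|\le1$, the map $\sigma(w)=(\nu\cdot y,w)$ parametrizes a subgroup of $\Hn$. We transport its product and distance to $\R^{2n}$. The product $ww'$ equals $w+w'$ plus an antisymmetric bilinear term, $w^{-1}=-w$, and Lebesgue measure is bi-invariant. Balls of radius $\rho$ have measure comparable to $\rho^{Q-1}$. For $0\le\ell<1$ put
\[
\Lambda_\ell(w)=2\int_\ell^1\chi_\rho(\sigma(w))\drho,\qquad\cL_\ell v(w)=\int\big(v(ww')-v(w)\big)\Lambda_\ell(w')\,dw'.
\]
We write $\Lambda=\Lambda_0$ and $\cL=\cL_0$, the latter being a principal value. The kernel $\Lambda$ is even and supported in $D_1$. It is bounded by $Cd(w,0)^{-Q-s}$, and it is comparable to this function near $0$. So $\cL$ is symmetric, has order $1+s$, and commutes with left translations. For $\ell>0$ we have $\cL_\ell v=A_\ell v-c_\ell v$, where
\[
A_\ell v(w)=\int v(ww')\Lambda_\ell(w')\,dw',\qquad c_\ell=\int\Lambda_\ell\to\infty\quad(\ell\to0).
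\]

\begin{lemma}\label{linear}
Given $N\in\mathbb N$ and $b_0>0$, there are $M,m,C$, independent of $\nu$, with the following property. Let $b$ be a constant with $|b|\le b_0$, let $g\in C^\infty(\R^{2n})$, and let $U\in L^\infty_{\rm loc}(\R^{2n})$ solve $\cL U-bU=g$ in distributions. Then $U\in C^N(\R^{2n})$ and
\[
\|U\|_{C^N(D_1)}\le C\big(\|U\|_{L^\infty(D_M)}+\|g\|_{C^m(D_M)}\big).
\]
\end{lemma}

\begin{proof}
By averaging left translates of $U$, it suffices to prove the estimate for smooth $U$. Let $v$ be smooth with $\cL v-bv=f$, and let $\zeta$ be a cutoff function that equals $1$ on $D_{2R}$, $R\ge1$. Test the equation with $\zeta^2v$ and use
\[
(v-v')(\zeta^2v-\zeta'^2v')=(\zeta v-\zeta'v')^2-vv'(\zeta-\zeta')^2,
\]
where primes denote values at $w'$. This gives
\[
\iint(\zeta v-\zeta'v')^2\Lambda(w^{-1}w')\,dw\,dw'\le C_R\big(\|v\|^2_{L^2(D_{CR})}+\|f\|^2_{L^2(D_{CR})}\big).
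\]

Put $\Delta_av(w)=v(aw)-v(w)$. For $w\in D_R$ and small $|a|$, \eqref{compare} gives $d(aw,w)\le\ell:=C_R|a|^{1/2}$. Insert $v(w')$ between $v(aw)$ and $v(w)$, and average over the $w'$ with $d(w',w)<\ell$. Since $\Lambda\ge c\ell^{-Q-s}$ at distances at most $2\ell$, we gain the factor $\ell^{1+s}\le\ell$ and obtain
\[
\|\Delta_av\|_{L^2(D_R)}\le C_R|a|^{1/4}\big(\|v\|_{L^2(D_{CR})}+\|f\|_{L^2(D_{CR})}\big).
\]
The function $\Delta_av$ solves the equation with right-hand side $\Delta_af$. By iteration, for $i\le m$ and $M$ large,
\[
\|\Delta_a^iU\|_{L^2(D_4)}\le C|a|^{i/4}\mathcal N,\qquad\mathcal N=\|U\|_{L^\infty(D_M)}+\|g\|_{C^m(D_M)}.
\]

Now take $\zeta\in C_c^\infty(D_2)$ equal to $1$ near $\overline D_1$. The discrete Leibniz rule gives $\|\Delta_a^m(\zeta U)\|_{L^2}\le C|a|^{m/4}\mathcal N$. Apply the spectral theorem to the unitary group of left translations by $a=\tau e$, with generator $Y$. It yields $\|Y^{N'}(\zeta U)\|_{L^2}\le C\mathcal N$ for $N'<m/4$. As $Y$ runs over a basis of right-invariant fields, the operator $\sum Y^{2N'}$ is elliptic. So $\zeta U$ is bounded in the Euclidean space $H^{N'}$. Choose $N'>N+n$ and use the Sobolev embedding.
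\end{proof}

\subsection{Compactness}
Fix an integer $k\ge2$ and put $\beta=k+\frac12$. Constants may now depend on $k$. We consider triples $(E,P,r)$ satisfying
\begin{equation}\label{hyp}
\begin{gathered}
E\text{ is $s$-minimal in }B_2,\quad P\in\mathcal P_k,\quad|P(0)|\le r^\beta,\quad|\nabla P|\le\tfrac1{10}\text{ in }D_2,\\
E\text{ is $\rho^\beta$-close to $P$ in $C_\rho$ for all }\rho\in[r,1].
\end{gathered}
\end{equation}
The coefficients of $P$ are then bounded, and $X_1(x-P(w))\ge\frac12$ in $B_2$.

\begin{lemma}\label{compact}
There is $C_*=C_*(n,s,k)$ with the following property. Let $(E_j,P_j,r_j)$ satisfy \eqref{hyp}, with $r_j\to0$. Then there is $U$ with $\|U\|_{C^{k+1}(D_1)}\le C_*$ such that, along a subsequence,
\[
\sup\big\{|r_j^{-\beta}(x-P_j(w))-U(\delta_{1/r_j}w)|:(x,w)\in\partial E_j\cap C_{r_j}\big\}\to0 .
\]
\end{lemma}

\begin{proof}
Put $F_j=\delta_{1/r_j}E_j$, $\tilde P_j(w)=r_j^{-1}P_j(\delta_{r_j}w)$, $\varphi_j=x-\tilde P_j(w)$ and $h_j=r_j^{\beta-1}$. Then $F_j$ is $h_j\rho^\beta$-close to $\tilde P_j$ in $C_\rho$ for $1\le\rho\le1/r_j$. Along a subsequence, the polynomials $\tilde P_j$ converge to $\nu\cdot y$ for some $|\nu|\le1$. Hence $F_j\to\{x<\nu\cdot y\}$ in $L^1_{\rm loc}$. We use the operators associated with this $\nu$. All statements on bounded sets below are meant for large $j$.

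\emph{Step 1: the forcing term.} Define
\[
f_j(\xi)=\int_0^1I_{\varphi_j}(\xi,\rho)\drho+\int_1^\infty I_{F_j}(\xi,\rho)\drho,\qquad g_j(w)=\frac{f_j(\tilde P_j(w),w)}{h_j}.
\]
By Lemma \ref{smooth} and dominated convergence, $f_j$ converges in $C^1_{\rm loc}$ to the corresponding function for the half-space $\{x<\nu\cdot y\}$. That function is invariant under left translations by the subgroup $\{x=\nu\cdot y\}$, so it depends only on $x-\nu\cdot y$. Its $x$-derivative on this subgroup is a constant $b$, with $|b|\le C$. Consequently, for $\xi=(x,w)$ in a bounded set with $\varphi_j(\xi)=O(h_j)$,
\begin{equation}\label{fj}
h_j^{-1}f_j(\xi)=g_j(w)+b\,h_j^{-1}\varphi_j(\xi)+o(1).
\end{equation}

We claim that, for every $M$,
\begin{equation}\label{high}
|\partial^\alpha g_j|\le C_{M,\alpha}\quad\text{in }D_M\qquad\text{whenever }|\alpha|\ge k.
\end{equation}
Drop the index $j$ and return to the original scale. Let $\varphi=x-P(w)$, $S=\{\varphi<0\}$ and $\varsigma(w)=(P(w),w)$. Then $g(w)=h^{-1}r^s\Xi(\delta_rw)$, where
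\[
\Xi(w)=\int_0^{1/4}I_\varphi\drho+\int_{1/4}^\infty I_E\drho+\int_r^{1/4}(I_E-I_S)\drho,
\]
and the integrands are evaluated at $(\varsigma(w),\rho)$. On $D_{Mr}$, the first two terms have bounded derivatives of every order; for the first this is Lemma \ref{smooth}.

For the third term, let $r\le\rho\le\frac14$ and $w\in D_{Mr}$. By \eqref{hyp},
\[
|(E\triangle S)\cap B_\rho(\varsigma(w))|\le C_M\rho^{Q-1+\beta}.
\]
The weight $\chi(\delta_{1/\rho}(\varsigma(w)^{-1}\eta))$ is a function of $\delta_{1/\rho}w\in D_M$ with bounded derivatives, because $\rho^{-1}P(\delta_\rho\cdot)$ has bounded coefficients. Hence
\[
\big|\partial_w^\alpha\big[(I_E-I_S)(\varsigma(w),\rho)\big]\big|\le C_{M,\alpha}\,\rho^{\beta-1-[\alpha]}.
\]
If $|\alpha|\ge k$, then $[\alpha]>\beta-1$, and integration gives $|\partial^\alpha\Xi|\le C_{M,\alpha}r^{\beta-1-s-[\alpha]}$ in $D_{Mr}$. This is \eqref{high}.

\emph{Step 2: an inequality at contact points.} Let $\Gamma_j=\partial F_j\cap\{|\varphi_j|\le1\}$, and put
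\[
u_j=\frac{\varphi_j}{h_j}\ \text{ on }\Gamma_j,\qquad\bar u_j(w)=\frac1{h_j}\int_{\{|\varphi_j|\le1\}}\big(\one_{F_j}-\one_{\{\varphi_j<0\}}\big)(x,w)\,dx .
\]
Over $D_M$, both functions are bounded by $C_M$. The fiber of $\Gamma_j$ over each $w\in D_M$ is nonempty, and $\bar u_j(w)$ lies between the minimum and the maximum of $u_j$ on it.

Let $\psi(w)$ be smooth. Suppose that $u_j-\psi$ attains its maximum over $\Gamma_j\cap\{|w-w_0|\le\rho_0\}$ at $\xi_j=(x_j,w_j)$, where $|w_j-w_0|\le\rho_0/2$. We claim that, for each fixed small $\ell>0$,
\begin{equation}\label{pre}
g_j(w_j)+b\,u_j(\xi_j)\le A_\ell\bar u_j(w_j)-c_\ell u_j(\xi_j)+C_\psi\ell^{1-s}+o(1).
\end{equation}
Indeed, Lemma \ref{EL} applies at $\xi_j$ to the function $\varphi_j-h_j\psi$ minus its value at $\xi_j$. With all integrands evaluated at $(\xi_j,\rho)$, it gives
\[
f_j(\xi_j)+\int_0^\ell\big(I_{\varphi_j-h_j\psi}-I_{\varphi_j}\big)\drho+\int_\ell^1\big(I_{F_j}-I_{\varphi_j}\big)\drho\le0 .
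\]
By Lemma \ref{smooth}, $I_{\varphi_j-\theta\psi}$ is smooth in $(\theta,\rho)$, uniformly in $j$, and vanishes at $\rho=0$ for all small $\theta$. So the first integrand is at most $C_\psi h_j\rho$ in absolute value. The second integral equals
\[
-2\int\big(\one_{F_j}-\one_{\{\varphi_j<\varphi_j(\xi_j)\}}\big)(\eta)\Big(\int_\ell^1\chi_\rho(\xi_j^{-1}\eta)\drho\Big)d\eta .
\]
The weight here is smooth with compact support, and the first factor vanishes there unless $|\varphi_j(\eta)|\le Ch_j$. For such $\eta=(x,w)$, twice the weight equals $\Lambda_\ell(w_j^{-1}w)+o(1)$. Integrating in $x$, we find that the second integral is
\[
-h_j\big(A_\ell\bar u_j(w_j)-c_\ell u_j(\xi_j)+o(1)\big).
\]
Together with \eqref{fj}, this proves \eqref{pre}. At a minimum point, \eqref{pre} holds with the inequality reversed and $C_\psi$ replaced by $-C_\psi$.

\emph{Step 3: passage to the limit.} Apply \eqref{pre} and its reverse with $\psi$ equal to a large positive or negative multiple of $|w-w_0|^2$. We see that each Euclidean ball of radius $\rho_0$ in $D_M$ contains a point where $g_j\le C_{M,\rho_0}$ and a point where $g_j\ge-C_{M,\rho_0}$. By \eqref{high} and interpolation, $\sup_{D_M}|\nabla g_j|\le C_M(1+\sup_{D_M}|g_j|)$. Since $D_M$ is convex,
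\[
\sup_{D_M}|g_j|\le C_{M,\rho_0}+C_M\rho_0\big(1+\sup_{D_M}|g_j|\big).
\]
For small $\rho_0$ this gives $\sup_{D_M}|g_j|\le C_M$.

Along a subsequence, then, $g_j\to g$ in $C^\infty_{\rm loc}$ and $\bar u_j\to U$ weakly-$*$ in $L^\infty_{\rm loc}$. Moreover,
\begin{equation}\label{universal}
\|g\|_{C^m(D_M)}+\|U\|_{L^\infty(D_M)}\le C_{m,M}
\end{equation}
with constants independent of the sequence.

Let $U^+(w)$ and $U^-(w)$ be the largest and smallest limits of $u_j(\xi_j)$ along subsequences of points $\xi_j\in\Gamma_j$ converging to $\sigma(w)$. These functions are locally bounded, and they are upper and lower semicontinuous respectively. Also $U^-\le U\le U^+$ a.e.

Suppose that a smooth $\psi$ touches $U^+$ from above at $w_0$. Replace $\psi$ by $\psi+|w-w_0|^2$. Along a subsequence, the maximum points in Step 2 then satisfy $w_j\to w_0$ and $u_j(\xi_j)\to U^+(w_0)$. Hence \eqref{pre} gives
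\begin{equation}\label{visc}
\liminf_{\ell\to0}\big[A_\ell U(w_0)-c_\ell U^+(w_0)\big]\ge g(w_0)+bU^+(w_0).
\end{equation}
The symmetric statement holds for $U^-$. It is important that the nonlocal term in \eqref{visc} contains $U$ rather than $U^+$.

\emph{Step 4: the three limits coincide.} For small $\theta>0$ consider the sup-convolution
\[
v_\theta(w)=\max_{|a|\le1}\big\{U^+(aw)-\theta^{-1}|a|^2\big\}.
\]
On bounded sets it is semiconvex and decreases to $U^+$ as $\theta\downarrow0$. Any maximizers $a=a_\theta(w)$ satisfy $a\to0$ and $U^+(aw)\to U^+(w)$, by upper semicontinuity.

By Aleksandrov's theorem, $v_\theta$ is touched from above by a quadratic polynomial at a.e.\ $w$. At such a point, $U^+$ is touched from above at $aw$, so \eqref{visc} holds at $aw$. Furthermore,
\[
U(aww')-U^+(aw)\le v_\theta(ww')-v_\theta(w)\quad\text{for a.e.\ }w'.
\]
Fix $\ell\in(0,1)$ and use this inequality for the part $\Lambda_{\ell'}-\Lambda_\ell\ge0$ of the kernel. We obtain
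\begin{equation}\label{supconv}
\liminf_{\ell'\to0}(\cL_{\ell'}-\cL_\ell)v_\theta(w)\ge\big[g+bU^+-A_\ell U+c_\ell U^+\big](aw).
\end{equation}
The points $ww'$ and $ww'^{-1}$ are symmetric about $w$, and $\int|w'|^2\Lambda(w')\,dw'<\infty$. By semiconvexity, $(\cL_{\ell'}-\cL_\ell)v_\theta$ is therefore bounded below, uniformly in $\ell'$. The right-hand side of \eqref{supconv} is bounded uniformly in $\theta$ and converges to the value of the bracket at $w$.

Multiply by $0\le\zeta\in C_c^\infty$. Apply Fatou's lemma as $\ell'\to0$, and again along a sequence $\theta\to0$. Using the symmetry of the operators, we arrive at
\[
\int U^+(\cL-\cL_\ell)\zeta+\int U\cL_\ell\zeta-c_\ell\int(U^+-U)\zeta\ge\int(g+bU^+)\zeta .
\]
As $\ell\to0$, the first term tends to zero, the second tends to $\int U\cL\zeta$, and $c_\ell\to\infty$. Hence $U^+=U$ a.e., and $\cL U-bU\ge g$ in distributions. The argument with $U^-$ gives the opposite inequality. By Lemma \ref{linear} and \eqref{universal}, $U\in C^{k+1}(\R^{2n})$ and $\|U\|_{C^{k+1}(D_1)}\le C_*$.

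Suppose finally that $U^+(w_1)>U(w_1)$ at some point. Maximizing $U^+-U-N|w-w_1|^2$ near $w_1$, with $N$ large, we find $w_0$ at which $U^+>U$ and $U^+$ is touched from above by a $C^2$ function. It is then also touched from above by a quadratic polynomial. At this point
\[
A_\ell U-c_\ell U^+=\cL_\ell U-c_\ell(U^+-U)\to-\infty,
\]
contrary to \eqref{visc}. Thus $U^+\le U$ everywhere, and similarly $U^-\ge U$. So $U^+=U^-=U$, which is the asserted uniform convergence.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{decay}
For each $k\ge2$ there is $\varepsilon_k>0$ with the following property. Let $E$ be $s$-minimal in $B_2$, with $0\in\partial E$, and let $E$ be $\varepsilon_k$-close to $0$ in $C_1$. Then there is $P\in\mathcal P_k$, with $P(0)=0$ and $|\nabla P|\le\frac1{10}$ in $D_2$, such that $E$ is $\rho^\beta$-close to $P$ in $C_\rho$ for all $\rho\in(0,1]$.
\end{proposition}

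\begin{proof}
Let $\varepsilon>0$ be small. Call $P_0=0,P_1,\dots,P_i\in\mathcal P_k$ a \emph{chain} for $E$ if the following two conditions hold:
\begin{itemize}
\item $E$ is $\varepsilon2^{-l\beta}$-close to $P_l$ in $C_{2^{-l}}$ for $l\le i$;
\item $|P_{l+1}-P_l|\le\varepsilon2^{-l\beta}$ in $D_{2^{-l}}$ for $l<i$.
\end{itemize}
The coefficient of $w^\alpha$ in $P_{l+1}-P_l$ is then at most $C\varepsilon2^{-l(\beta-[\alpha])}$, and $\beta-[\alpha]\ge\frac12$. Summing, we see that the coefficients of $P_i$ are at most $C\varepsilon$, and that $|P_i-P_l|\le C\varepsilon2^{-l\beta}$ in $D_{2^{-l}}$. Also $|P_i(0)|\le\varepsilon2^{-i\beta}$, since $0\in\partial E$. We may therefore fix $\varepsilon=\varepsilon(n,k)$ so that $(E,P_i,2^{-i})$ satisfies \eqref{hyp} for every chain.

We claim that there is $i_0=i_0(n,s,k)$ such that every chain with $i\ge i_0$ can be extended by one term. If not, there are sets $E_j$ and non-extendable chains with lengths $i_j\to\infty$. Write $P_j$ for their last terms, and $r_j=2^{-i_j}$.

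For each $R=1,2,4,\dots$, the triples $(E_j,P_j,Rr_j)$ satisfy \eqref{hyp} for large $j$. Apply Lemma \ref{compact} for every such $R$ and take a diagonal subsequence. Every fiber over $D_{Rr_j}$ meets $\partial E_j\cap C_{Rr_j}$, so the limits are compatible. They have the form $R^{-\beta}U(\delta_R\cdot)$ for a single function $U$ on $\R^{2n}$, and
\[
|\partial^\alpha U|\le C_*R^{\beta-[\alpha]}\quad\text{in }D_R,\qquad|\alpha|\le k+1 .
\]
Letting $R\to\infty$, we see that all derivatives of order $k+1$ vanish. So $U$ is a polynomial. The case $\alpha=0$ shows that $U\in\mathcal P_k$. The first condition for the chain gives $|U|\le\varepsilon$ in $D_1$.

By the uniform convergence, $E_j$ is $o(r_j^\beta)$-close in $C_{r_j/2}$ to $P_j+r_j^\beta U(\delta_{1/r_j}\cdot)$. For large $j$ this polynomial extends the chain, a contradiction.

Put $\varepsilon_k=\varepsilon2^{-i_0\beta}$. Then $P_0=\dots=P_{i_0}=0$ is a chain, and it extends indefinitely. The limit $P=\lim P_i$ has the required properties.
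\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We first fix $k\ge2$. We show that \eqref{flat}, with $\varepsilon_0$ small depending also on $k$, makes $\partial E\cap B_{1/2}$ a non-characteristic hypersurface of Euclidean class $C^{\beta/2}$.

Let $\xi_0=(x_0,w_0)\in\partial E\cap B_{1/2}$. The set $\delta_4(\xi_0^{-1}E)$ is $s$-minimal in $B_2$ and $8\varepsilon_0$-close to $0$ in $C_1$. Let $P$ be given by Proposition \ref{decay}, and let $\Phi(\xi)$ be the value of $\frac14(x-P(w))$ at the point $\delta_4(\xi_0^{-1}\xi)$. In $B_{1/4}(\xi_0)$, the function $\Phi$ has bounded derivatives and satisfies $\partial_x\Phi\ge\frac12$ and $X_1\Phi\ge\frac12$. Also $\Phi(\xi_0)=0$. So the zero set of $\Phi$ near $\xi_0$ is a graph $x=q_{\xi_0}(w)$ over $|w-w_0|<c$, and all derivatives of $q_{\xi_0}$ are bounded independently of $\xi_0$.

Let $(x,w)\in\partial E\cap B_1$ with $|w-w_0|<c$. Since $|x-x_0|\le2\varepsilon_0$, Proposition \ref{decay} and \eqref{compare} give
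\[
|x-q_{\xi_0}(w)|\le C\big(|x-x_0|+|w-w_0|\big)^{\beta/2}.
\]
As $\beta/2>1$, for small $c$ and $\varepsilon_0$ this implies $|x-x_0|\le C|w-w_0|$. By \eqref{flat}, every fiber near $w_0$ meets $\partial E$. Thus $\partial E\cap B_{1/2}$ is locally the graph of a Lipschitz function $u$, with $E$ below it, and
\[
|u(w)-q_{\xi_0}(w)|\le C|w-w_0|^{\beta/2}
\]
at each of its points $\xi_0$. Since $\beta/2$ is not an integer, Campanato's characterization of H\"older spaces \cite{Cam} gives $u\in C^{\beta/2}_{\rm loc}$. The tangent plane at $\xi_0$ is $\ker d\Phi(\xi_0)$, so $\xi_0$ is not characteristic.

Now fix $\varepsilon_0$ by taking $k=2$. Then $\partial E\cap B_{1/2}$ is $C^1$ and non-characteristic. At each of its points $\xi_0$, after a rotation, the sets $\delta_{1/r}(\xi_0^{-1}E)$ satisfy \eqref{flat} with a constant that tends to zero with $r$. The first part therefore applies near $\xi_0$ for every $k$. Hence the boundary is $C^\infty$.
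\end{proof}

\section{The singular set}\label{sec5}

We begin with two consequences of Theorem \ref{thm2}.

\begin{lemma}\label{usc}
\begin{itemize}
\item[(a)] Let $E_j\to E$ as in Lemma \ref{basic}(c). Each point outside $\Sigma(E)$ has a neighborhood that is disjoint from $\Sigma(E_j)$ for all large $j$. In particular, an open set containing $\Sigma(E)\cap\overline B_1$ contains $\Sigma(E_j)\cap\overline B_1$ for large $j$.
\item[(b)] If $E$ is $s$-minimal in $\Omega$, the regular points are dense in $\partial E\cap\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For points outside $\partial E$, use Lemma \ref{basic}(c). At a regular point, after a translation, rotation and dilation, $E$ satisfies \eqref{flat} in $B_2$ with $\varepsilon_0/2$. By Lemma \ref{basic}(c), $E_j$ satisfies \eqref{flat} for large $j$, and Theorem \ref{thm2} applies.

(b) Let $B\Subset\Omega$ be a ball centered on $\partial E$. By Theorem \ref{thm1}, $\nabla_H\one_E$ is a finite measure in $B$. It is not zero, since $\one_E$ is not constant in $B$. By (Q1), the blow-ups of $E$ at some point of $B$ converge to a vertical half-space. This point lies on $\partial E$, and it is regular by (a).
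\end{proof}

The next lemma takes the place of the classification of blow-ups as cones.

\begin{lemma}\label{rigid}
Let $E$ be $s$-minimal in $\Hn$. Suppose that $T\one_E$ has a sign and vanishes in a neighborhood of some regular point. Then $E=E'\times\R$ up to a null set, and $\cH^{Q-2}(\Sigma(E))=0$.
\end{lemma}

\begin{proof}
Let $\xi_1$ be the regular point, and let $E_\tau=(0,\tau)E$. For small $\tau$, the sets $E$ and $E_\tau$ agree near $\xi_1$, and one of them contains the other up to a null set. Both are $s$-minimal. Subtracting the two identities \eqref{H0} at $\xi_1$ gives
\[
\int_{E\triangle E_\tau}K(\xi_1^{-1}\eta)\,d\eta=0 .
\]
So $E_\tau=E$ a.e.\ for all small $\tau$, and $E=E'\times\R$.

We next check that $E'$ is a Euclidean minimizer. Observe that $\int_\R K(z,t)\,dt=c_0|z|^{-2n-s}$, and let $\Per'$ be the perimeter in $\R^{2n}$ defined by this kernel. Let $F'=E'$ outside a Euclidean ball $D$. Put $Z_h=D\times(-h,h)$ for $h\ge1$, and let $F$ equal $F'\times\R$ in $Z_h$ and $E$ elsewhere. By Fubini's theorem,
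\[
\Per_s(F;Z_h)=2h\Per'(F';D)+O(e_h),\qquad e_h=L\big(Z_h,(D\times\R)\setminus Z_h\big),
\]
and the same formula holds for $E$ and $E'$.

The error $e_h$ is bounded as $h\to\infty$. Indeed, consider a point of $Z_h$ with $h-|t|=\lambda$. By \eqref{compare}, the integral of the kernel over $(D\times\R)\setminus Z_h$ is $O(\lambda^{-s})$ for bounded $\lambda$. For large $\lambda$ it is $O(\lambda^{1-(Q+s)/2})$, which is integrable at infinity because $Q+s>4$. Dividing the minimality inequality by $2h$ and letting $h\to\infty$ gives $\Per'(E';D)\le\Per'(F';D)$.

Let $\Sigma'$ be the set from (Q2), with $N=2n$. Over a $C^1$ point of $\partial E'$, the set $E$ is flat at small scales. So $\Sigma(E)\subset\Sigma'\times\R$ by Theorem \ref{thm2}. A bounded part of the cylinder over a Euclidean ball of radius $\rho\le1$ and center $z_0$ is covered by $C\rho^{-2}$ balls $B_{2\rho}((z_0,i\rho^2))$, $i\in\mathbb Z$. Since $\Sigma'$ has zero $(2n-2)$-dimensional Hausdorff measure, we conclude that $\cH^{2n}(\Sigma'\times\R)=0$.
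\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Density of the regular points is Lemma \ref{usc}(b). Put $d=Q-2$. We estimate $\Sigma=\Sigma(E)$ in two steps.

\emph{Step 1: $\cH^d(\Sigma)=0$.} Suppose otherwise. By Theorem \ref{thm1}, $\mu=T\one_E$ is a signed Radon measure in $\Omega$. Apply the second part of (Q3) to the restriction of $|\mu|$ to $\Omega\setminus\Sigma$. Apply it also to $\mu^+$ and $\mu^-$ on the two sets of a Hahn decomposition. Together with the first part of (Q3), this gives $\xi\in\Sigma$, $c>0$ and radii $r_j\to0$ such that
\begin{itemize}
\item[(i)] $\cH^d_\infty(\Sigma\cap B_{r_j}(\xi))\ge cr_j^d$;
\item[(ii)] $|\mu|(B_r(\xi)\setminus\Sigma)=o(r^d)$ as $r\to0$;
\item[(iii)] one of $\mu^+(B_r(\xi))$ and $\mu^-(B_r(\xi))$ is $o(r^d)$ as $r\to0$.
\end{itemize}
Along a subsequence, $E_j=\delta_{1/r_j}(\xi^{-1}E)$ converges to a set $E_\infty$ that is $s$-minimal in $\Hn$. By (i) and Lemma \ref{usc}(a),
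\begin{equation}\label{positive}
\cH^d(\Sigma(E_\infty))>0 .
\end{equation}
In particular $\partial E_\infty\ne\emptyset$, so $E_\infty$ has a regular point by Lemma \ref{usc}(b).

The measure $T\one_{E_j}$ is the image of $r_j^{-d}\mu$ under the rescaling, and it converges to $T\one_{E_\infty}$ in distributions. By (iii), $T\one_{E_\infty}$ has a sign. A regular point of $E_\infty$ has a neighborhood disjoint from $\Sigma(E_j)$ for large $j$. By (ii), $T\one_{E_\infty}$ vanishes in that neighborhood. Lemma \ref{rigid} now contradicts \eqref{positive}.

\emph{Step 2: improving the exponent.} We claim that there are $\gamma>0$ and $R\ge3$ with the following property. If $E$ is $s$-minimal in $B_R$, then $\Sigma(E)\cap\overline B_1$ is covered by finitely many balls $B_{\rho_i}(\xi_i)$ with
\begin{equation}\label{cover}
\xi_i\in B_{3/2},\qquad\rho_i\le\tfrac12,\qquad\sum_i\rho_i^{d-\gamma}\le\tfrac12 .
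\end{equation}
Otherwise there are counterexamples $E_j$ with $\gamma=1/j$ and $R=j$. A subsequence converges to a set $E$ that is $s$-minimal in $\Hn$. By Step 1, the compact set $\Sigma(E)\cap\overline B_1$ is covered by finitely many open balls with $\xi_i\in B_{3/2}$, $\rho_i\le\frac12$ and $\sum\rho_i^d<\frac12$. By Lemma \ref{usc}(a), the same balls satisfy the claim for $E_j$ when $j$ is large. This is a contradiction.

Since $B_{R\rho_i}(\xi_i)\subset B_R$, the claim can be applied again in each ball of \eqref{cover}. After $m$ steps, $\Sigma(E)\cap\overline B_1$ is covered by balls of radii $\rho\le2^{-m}$ with $\sum\rho^{d-\gamma}\le2^{-m}$. Hence $\cH^{d-\gamma}(\Sigma(E)\cap\overline B_1)=0$. The theorem follows by translation, dilation and a countable covering of $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
As in Lemma \ref{basic}(a), $\mathcal E(u;U)<\infty$ for $U\Subset\Omega$. For $h>0$ put $u_h=\min\{(u-\lambda)_+,h\}$. Both $u_h$ and $u-u_h$ are nondecreasing functions of $u$, so
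\[
\mathcal E(u;U)=\mathcal E(u_h;U)+\mathcal E(u-u_h;U).
\]
If $v=u_h$ outside $U$, minimality and the triangle inequality give $\mathcal E(u;U)\le\mathcal E(v;U)+\mathcal E(u-u_h;U)$. Thus $u_h$ is a minimizer, and so is $u_h/h$.

As $h\to0$, the functions $u_h/h$ converge boundedly and pointwise to $\one_{\{u>\lambda\}}$. The comparison \eqref{stability} applies equally to bounded functions, with $B$ replaced by a finite union of balls containing $\overline U$. It shows that $\{u>\lambda\}$ is $s$-minimal in $\Omega$, so Theorem \ref{thm3} applies. Integrating the estimate of Theorem \ref{thm1} in $\lambda$ gives $u\in BV_{\rm loc}(\Omega)$.
\end{proof}

\begin{remark}\label{example}
The singular set cannot be removed. Write $z=(z_1,z_2)\in\R^n\times\R^n$, and let $\varphi=t-\frac12z_1\cdot z_2$ and $E=\{\varphi<0\}$. For $\eta=(z_1',z_2',t')$ we have
\[
\varphi(\xi\eta)-\varphi(\xi)=t'-z_2\cdot z_1'-\tfrac12z_1'\cdot z_2'.
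\]
This changes sign under $(z_1',z_2',t')\mapsto(-z_1',z_2',-t')$, so $I_\varphi\equiv0$. Let $F=E$ outside a bounded open set $U$. Then
\[
|\one_F(\xi)-\one_F(\eta)|\ge\sgn(\varphi(\eta)-\varphi(\xi))\,(\one_F(\xi)-\one_F(\eta)),
\]
with equality for $F=E$. Integrate over $\mathcal C_U$ against $\chi_\rho(\xi^{-1}\eta)$. The right-hand sides for $F$ and $E$ differ by $2\int(\one_F-\one_E)I_\varphi\,d\xi=0$. Integrating in $\rho$ shows that $E$ is $s$-minimal in $\Hn$; this is the calibration argument of \cite{Cab,CDPP}. Since $\nabla_H\varphi=(-z_2,0)$, the singular set is $\{z_2=0,\ t=0\}$, which has dimension $n$.

The same argument applies to $\varphi=x_1$ and to $\varphi=t$. These two examples show that the powers of $r$ in Theorem \ref{thm1} are optimal.
\end{remark}

\end{document}
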